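\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}

\title[Commutators with a unitary factor]
{Commutators with a unitary factor in finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an element of a finite von Neumann algebra whose
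center-valued trace vanishes. We show that $A=UC-CU$ with $U$ unitary
and $\norm C\le4000\norm A$. The first factor can instead be taken
self-adjoint, at the cost of a factor $\pi$. For self-adjoint $A$ the
constant $4000$ can be replaced by $1+\eps$. No constant below $1$ is
possible, even if both factors are unrestricted.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every trace-zero complex matrix $A$ is a commutator $[B,C]=BC-CB$
\cite{Shoda}. Johnson, Ozawa and Schechtman \cite{JOS} showed that in
dimension $n$ one can achieve
$\norm B\norm C\le K_\eps n^\eps\norm A$ with $B$ normal, and
Ravichandran and Srivastava \cite{RS} lowered the growth to
$300e^{9\sqrt{\log n}}$. The dependence on $n$ was removed by Shen,
Wang and Zhi \cite{SWZ} and, by another method, by Tran \cite{Tran}.

In type $\mathrm{II}_1$ factors, the existence of a single commutator
representation is due to Wen, Fang and Yao \cite{WFY}. Wang
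\cite{Wang} then proved that $\norm B\norm C\le K\norm A$ can be
achieved in every finite von Neumann algebra, with
\[
K=2^{\,2^{\,2^{46}}}.
\]
The proofs in \cite{SWZ,Tran,Wang} pass through non-unitary
similarities, and their theorems do not provide a normal factor.
Moreover, no uniform bound holds if a factor must be diagonal in a
prescribed basis \cite[Theorem~1.2]{SWZ}.

We reduce the constant to $4000$ and at the same time make one factor
unitary. Write $T_\M$ for the normalized center-valued trace of a
finite von Neumann algebra $\M$.

\begin{theorem}\label{thm:main}
Let $\M$ be a finite von Neumann algebra and let $A\in\M$ satisfy
$T_\M(A)=0$. There are a unitary $U\in\M$ and $D\in\M$ with
\begin{equation}\label{eq:main}
A=UDU^*-D,\qquad \norm D\le4000\norm A.
\end{equation}
Consequently $A=[U,C]$ with $\norm C\le4000\norm A$. Also $A=[B,C']$
with $B=B^*$ and $\norm B\norm{C'}\le4000\pi\norm A$.
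\end{theorem}

To our knowledge, a dimension-free bound with a normal factor is new
even for matrices. The last assertion is a finite counterpart of
Halpern's description of the self-adjoint commutators in properly
infinite algebras \cite{Halpern}.

For self-adjoint elements we find the optimal constant.

\begin{theorem}\label{thm:sa}
If in addition $A=A^*$, then for every $\eps>0$ one can achieve
$\norm D\le(1+\eps)\norm A$ in \eqref{eq:main}. Conversely, let $K<1$.
Every type $\mathrm{II}_1$ factor, and every $M_n(\C)$ with $n$ large,
contains a trace-zero $A=A^*$ that has no representation $A=[B,C]$ with
$\norm B\norm C\le K\norm A$.
\end{theorem}

Thus the best constant for general $A$ lies between $1$ and $4000$.
We do not determine it. Theorem~\ref{thm:main} also gives Dixmier
averaging along the powers of one unitary, and paving, at the optimal
rate.

\begin{corollary}\label{cor:rate}
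Let $A$ and $U$ be as in Theorem~\ref{thm:main}, and let $N\ge1$. Then
\[
\Bigl\|\frac1N\sum_{k=0}^{N-1}U^kAU^{-k}\Bigr\|\le\frac{8000}N\norm A.
\]
There are orthogonal projections $p_1,\dots,p_N$ with sum $1$ such that
$T_\M(p_jAp_j)=0$ and $\norm{p_jAp_j}\le8000\pi\norm A/N$.
The order $1/N$ cannot be improved in either statement.
\end{corollary}

To describe the proof, write $A=G+\ii H$ with $G,H$ self-adjoint, and
call the $L^1$-distance from $G$ to the scalars its mass. If the mass is
comparable to the norm, Section~\ref{sec:high} removes $G$ by
compressing to boundedly many corners. What remains in each corner is
a multiple of a self-adjoint element. If the mass $\mu$ is small,
Section~\ref{sec:low} paves $A$ with about $1/\mu$ corners so that the
norm drops to $O(\mu)$ and no mass is lost. A single step therefore
reaches the first case. Section~\ref{sec:assembly} assembles the pieces
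and proves \eqref{eq:main} in factors. Section~\ref{sec:sa} treats
self-adjoint elements, Section~\ref{sec:finite} passes to general
finite algebras, and Section~\ref{sec:lower} gives the lower bound.

Several ingredients come from earlier work. A division into high and
low mass underlies \cite{SWZ,Tran,Wang}, and Tran \cite{Tran} uses the
two spectral halves of $G$. Assembly by Sylvester equations is used in
\cite{JOS}. From \cite{Wang} we adapt the infinite tree, the cyclic
relabelling that makes traces vanish exactly, and the passage from
factors to finite algebras. Lemma~\ref{lem:hollow} refines a theorem of
Damm and Fa\ss bender \cite{DF}. Chains of $2\times2$ blocks like the
one in Lemma~\ref{lem:tower} are familiar from work on linear
combinations of projections; see \cite{Rab}. Burgstaller \cite{Burg}
studies self-adjoint elements of the Jiang--Su algebra, and he fixes
traces through a scalar matrix of partial traces, as we do.
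Section~\ref{sec:sa} transfers Kwapie\'n's coboundary theorem
\cite{BBS} to $\mathrm{II}_1$ factors; a related iteration for
multiplicative commutators appears in \cite{WWZ}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Until Section~\ref{sec:finite}, $(\M,\tau)$ is a finite factor with its
normalized trace, and $\norm X_2=\tau(X^*X)^{1/2}$. We write $\Tr$ for
the unnormalized matrix trace and $p^\perp=1-p$. A partition is a finite
ordered family of nonzero orthogonal projections with sum $1$, unless
it is called countable.

For $X=X^*$, let $\osc(X)$ be the diameter of its spectrum, and define
its \emph{mass} by
\[
\mu(X)=\min_{c\in\R}\tau(|X-c|).
\]
For a compression $pXp$, both quantities are computed in $p\M p$ with
its normalized trace. The minimum is attained at any median $c$ of $X$.
There is a self-adjoint contraction $\sigma$ commuting with $X$ such that
\begin{equation}\label{eq:sigma}
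\tau(\sigma)=0,\qquad \sigma(X-c)=|X-c|.
\end{equation}
It can be taken to be a symmetry unless $\M=M_n(\C)$ with $n$ odd. In a
$\mathrm{II}_1$ factor it can be chosen in any maximal abelian
subalgebra containing $X$. Conversely, $\mu(X)\ge\tau(X\sigma')$ for
every trace-zero self-adjoint contraction $\sigma'$. Clearly
$\mu(X)\le\osc(X)/2$. If $\tau(X)=0$, then
\begin{equation}\label{eq:median}
|c|\le\mu(X),\qquad \norm X_2^2=\tau(X(X-c))\le\norm X\,\mu(X).
\end{equation}

\subsection{Partitions and coboundaries}
For $B=B^*$ put $\partial_B(D)=e^{\ii B}De^{-\ii B}-D$. Given a partition
$\mathbf p=(p_1,\dots,p_r)$, define
\[
B_{\mathbf p}=\sum_{j=1}^r\frac{(2j-1-r)\pi}r\,p_j,\qquad
\alpha=\Ad e^{\ii B_{\mathbf p}},\qquad
\Gamma_{\mathbf p}=\frac1r\sum_{k=0}^{r-1}\Bigl(k-\frac{r-1}2\Bigr)\alpha^k.
\]
Then $\alpha^r=\mathrm{id}$, and $E=\frac1r\sum_{k<r}\alpha^k$ is the
pinching $X\mapsto\sum_jp_jXp_j$. Direct computation gives
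\begin{equation}\label{eq:Gamma}
(\alpha-1)\Gamma_{\mathbf p}=1-E,\qquad
E\Gamma_{\mathbf p}=\Gamma_{\mathbf p}E=0,\qquad
\norm{\Gamma_{\mathbf p}}\le r/4.
\end{equation}
Suppose that $X$ and $c$ are self-adjoint, that $c$ commutes with every
$p_j$, and that $-P\le X-c\le P$. The coefficients of
$\Gamma_{\mathbf p}$ have modulus at most $1/2$, so
$\pm\Gamma_{\mathbf p}(X)\le\frac r2E(P)$. Hence
\begin{equation}\label{eq:dom}
\norm{\Gamma_{\mathbf p}(X)}\le\frac r2\max_j\norm{p_jPp_j}.
\end{equation}

The next lemma is classical; compare \cite{Fong} and
\cite[Lemma~2.1]{SWZ}.

\begin{lemma}\label{lem:order}
Let $x_1,\dots,x_k$ be real numbers with sum zero, lying in an interval
of length $w$. After reordering, $x_\beta=r_\beta-r_{\beta-1}$ for some
$r_0,\dots,r_k\in[-w/2,w/2]$ with $r_k=r_0$. Hence every trace-zero
Hermitian matrix $X$ equals $\partial_B(D)$ with $\norm B\le\pi$ and
$\norm D\le\osc(X)/2$.
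\end{lemma}

\begin{proof}
Choose an unused nonpositive term when the current partial sum is
nonnegative, and an unused positive term otherwise. The partial sums
stay in $[\min x_\beta,\max x_\beta]$. Subtract the midpoint of this
interval to obtain the $r_\beta$. For the last assertion, apply this to
the eigenvalues of $X$, let $D=\diag(r_0,\dots,r_{k-1})$, and let
$e^{\ii B}$ be the cyclic shift.
\end{proof}

\subsection{Quoted results}
We use the following four theorems.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} A trace-zero complex matrix has zero diagonal in some
orthonormal basis \cite{Fillmore}.
\item\label{Q2} If $X_1,X_2,X_3$ are Hermitian $d\times d$ matrices and
$d\ge3$, then $\{(\langle X_lv,v\rangle)_{l=1}^3:\norm v=1\}$ is convex
\cite{AP}.
\item\label{Q3} Let $\mathcal A\subseteq\M$ be a diffuse abelian von
Neumann subalgebra, $\mathcal F\subset\M$ a finite set, and
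$\varphi\in\mathcal A$ with $0\le\varphi\le1$. Some projection
$Q\in\mathcal A$ satisfies $\tau(QY)=\tau(\varphi Y)$ for all
$Y\in\mathcal F$. This is Lyapunov's theorem \cite{Lind}. By repetition,
$\mathcal A$ contains a partition into any given number of projections
that share each $\tau(Y)$ equally.
\item\label{Q4} If $f\in L^\infty[0,1]$ is real with mean zero and
$\eta>0$, then $f=g\circ S-g$ for a measure-preserving automorphism $S$
(mod $0$) and a real function $g$ with
$\norm g_\infty\le\norm f_\infty+\eta$ \cite{BBS}.
\end{enumerate}
The last one is needed only for Theorem~\ref{thm:sa}.

\section{The high-mass case}\label{sec:high}

\subsection{Matrices}
We call a vector in $\C^s$ \emph{flat} if all its coordinates have
modulus $s^{-1/2}$.

\begin{lemma}\label{lem:tower}
Let $s$ be even, let $2s$ divide $n$, and let $X\in M_n(\C)$ be Hermitian
with trace zero and $s\mu(X)\ge3\osc(X)$. There are $c\in\R$ and an
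identification $M_n(\C)=M_s(\C)\otimes M_{n/s}(\C)$ such that the
projection $p=vv^*\otimes1$ satisfies
\[
pXp=0,\qquad \norm{p\,|X-c|\,p}\le\frac2s\bigl(s\mu(X)+\osc(X)\bigr)
\]
for every flat vector $v$.
\end{lemma}

\begin{proof}
Put $w=\osc(X)$, $\mu=\mu(X)$ and $k=n/s$, so that $k$ is even. Let
$\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues, and let
$c=\lambda_{n/2}$. Form $k$ groups, the $\beta$-th consisting of
$\lambda_{\beta+jk}$ for $0\le j<s$. Put
\[
x_\beta=\sum_j\lambda_{\beta+jk},\qquad
\Delta_\beta=\sum_j|\lambda_{\beta+jk}-c|.
\]
Any two groups interlace, so
$\sum_j|\lambda_{\beta+jk}-\lambda_{\beta'+jk}|\le w$. Hence the
$x_\beta$ lie in an interval of length $w$, and so do the
$\Delta_\beta$. Their averages are $0$ and $s\mu$. In particular
\[
2w\le s\mu-w\le\Delta_\beta\le s\mu+w.
\]
Renumber the groups as in Lemma~\ref{lem:order}, so that
$x_\beta=r_\beta-r_{\beta-1}$ with $|r_\beta|\le w/2$ and $r_k=r_0$.

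Fix $\beta$. Pair the upper half of the group with its lower half. Each
of the $s/2$ pairs has $c$ between its two members. Let $a_j$ be the
midpoint and $d_j\le w$ the length of the $j$-th pair, so that
$\sum_jd_j=\Delta_\beta$. The numbers $d_1,\dots,d_{s/2}$ and
$|r_{\beta-1}+r_\beta|$ are at most $w$, and their sum is at least $2w$.
So each is at most the sum of the others, and they are the side lengths
of a closed, possibly degenerate, plane polygon. We may therefore choose
unit vectors $(\xi_j,\zeta_j)\in\R^2$ with
$\sum_jd_j(\xi_j,\zeta_j)=(0,-r_{\beta-1}-r_\beta)$. The matrix
\[
Y_{\beta,j}=a_j+\frac{d_j}2
\begin{pmatrix}\zeta_j&\xi_j\\ \xi_j&-\zeta_j\end{pmatrix}
\]
has the $j$-th pair as its eigenvalues. Moreover,
\[
\sum_jY_{\beta,j}=\diag(-r_{\beta-1},r_\beta),\qquad
\sum_j|Y_{\beta,j}-c|\le\Delta_\beta.
\]

Let $Y_{\beta,j}$ act on the coordinates $\beta-1$ and $\beta$ of
$\C^k$, taken modulo $k$. For $1\le j\le s/2$ put
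\[
X_j=\bigoplus_{\beta\text{ odd}}Y_{\beta,j},\qquad
X_{j+s/2}=\bigoplus_{\beta\text{ even}}Y_{\beta,j}.
\]
In $\sum_{l=1}^sX_l$, coordinate $\beta$ receives $r_\beta$ from group
$\beta$ and $-r_\beta$ from group $\beta+1$. Thus $\sum_lX_l=0$, and
$\sum_l|X_l-c|\le2(s\mu+w)$. The matrix $\diag(X_1,\dots,X_s)$ has the
same eigenvalues as $X$, so we may identify the two. Compression by
$vv^*\otimes1$ averages the diagonal blocks, which gives both assertions.
\end{proof}

The freedom in $v$ lets us control the trace of a second matrix.

\begin{proposition}\label{prop:highmat}
Let $s\ge2$ be a power of two and let $2s$ divide $n$. Let
$G,H\in M_n(\C)$ be Hermitian with trace zero, and suppose
$s\mu(G)\ge3\osc(G)$. There is a partition $p_1,\dots,p_s$ with
$p_jGp_j=0$ and $\tau(p_jH)=0$ for all $j$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:tower} to $G$, and let $Y\in M_s(\C)$ be the partial
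trace of $H$. It suffices to find a flat orthonormal basis in which the
trace-zero Hermitian matrix $Y$ has zero diagonal.

We use induction on $s$, the case $s=1$ being trivial. For $|z|=1$ and
$l\le s/2$, put $u_l^\pm=(e_l\pm ze_{l+s/2})/\sqrt2$. Then
\[
\sum_l\langle Yu_l^\pm,u_l^\pm\rangle
=\pm\operatorname{Re}\Bigl(z\sum_lY_{l,l+s/2}\Bigr),
\]
which vanishes for a suitable $z$. Apply the induction hypothesis to the
compressions of $Y$ to the spans of $(u_l^+)$ and of $(u_l^-)$. A vector
that is flat in either of these bases is flat in $\C^s$.
\end{proof}

\subsection{Type $\mathrm{II}_1$ factors}
Here we obtain compressions that are only arbitrarily small. The number
of projections does not depend on the accuracy, and the trace identities
remain exact.

\begin{lemma}\label{lem:approx}
Let $\M$ be of type $\mathrm{II}_1$, let $s$ be even, and let
$X=X^*\in\M$ have trace zero and satisfy $s\mu(X)>3\osc(X)$. For every
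finite set $\mathcal F\subset\M$ and every $\eps>0$, there is a partition
$\mathbf p=(p_1,\dots,p_s)$ with
\[
\norm{p_jXp_j}\le\eps,\qquad
\norm{\Gamma_{\mathbf p}(X)}\le s\mu(X)+\osc(X)+\eps,
\]
and with $\tau(p_jY)=\tau(Y)/s$ for all $Y\in\mathcal F\cup\{1,X\}$.
\end{lemma}

\begin{proof}
Put $w=\osc(X)$. Choose a trace-preserving copy of $L^\infty[0,1]$ in
$\M$ in which $X$ is a monotone function $q$. Let $n$ be a large multiple
of $2s$. Up to finitely many points, divide $(0,1)$ into finitely many
open intervals $J_a$ on which each function $u\mapsto q((l+u)/n)$,
$0\le l<n$, oscillates by at most $1/n$. Fix $u_a\in J_a$.

For fixed $a$, the indicator functions $f_{a,l}$ of the intervals
$(l+J_a)/n$ have equal trace. They are therefore the diagonal matrix
units of a copy $\N_a\subset\M$ of $M_n(\C)$. Denote its unit by $z_a$,
and put
\[
X_a=\sum_lq\bigl((l+u_a)/n\bigr)f_{a,l}.
\]
The step function equal to $q((l+u_a)/n)$ on $(l/n,(l+1)/n)$ is within
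$w/n$ of $q$ in $L^1$. So in $\N_a$ the element $X_a$ has trace of
modulus at most $w/n$, mass within $w/n$ of $\mu(X)$, and oscillation at
most $w$. Let $X_a^0$ be its trace-zero part and $X^0=\sum_aX_a^0$. Then
$\norm{X-X^0}\le(1+w)/n$.

For large $n$, Lemma~\ref{lem:tower} applies to every $X_a^0$, with some
scalar $c_a$. Using the Fourier basis of $\C^s$ and summing over $a$, we
obtain a partition $(\bar p_j)_{j\in\mathbb Z/s}$ in $\bigoplus_a\N_a$.
With $c=\sum_ac_az_a$, it satisfies
\begin{equation}\label{eq:barp}
\bar p_jX^0\bar p_j=0,\qquad
\norm{\bar p_j|X^0-c|\bar p_j}\le\frac2s\Bigl(s\mu(X)+\frac{sw}n+w\Bigr).
\end{equation}

The relative commutant of $\bigoplus_a\N_a$ is diffuse. By \ref{Q3} it
contains a partition $(y_t)_{t\in\mathbb Z/s}$ with
$\tau(y_t\bar p_jY)=\tau(\bar p_jY)/s$ for all $j,t$ and all
$Y\in\mathcal F\cup\{1,X\}$. Put $p_j=\sum_ty_t\bar p_{j+t}$. This is a
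partition with $\tau(p_jY)=\tau(Y)/s$. It commutes with $c$ and also
satisfies \eqref{eq:barp}. The two norm estimates now follow for large
$n$ from \eqref{eq:dom} and \eqref{eq:Gamma}.
\end{proof}

We shall apply this lemma twice, first to $G$ and then to the
compressions of $H$. The size of the second partition depends on the
masses of those compressions. We therefore need a lower bound for these
masses that does not depend on the accuracy of the first step.

\begin{proposition}\label{prop:highII}
Let $\M$ be of type $\mathrm{II}_1$ and let $s$ be even. Let $G,H\in\M$ be
self-adjoint with trace zero, and suppose $s\mu(G)>3\osc(G)$. There is
$\delta>0$ with the following property. For every $\eps>0$ there is a
partition $p_1,\dots,p_s$ such that, for each $j$,
\[
\tau(p_jG)=\tau(p_jH)=0,\qquad \norm{p_jGp_j}\le\eps,
\]
and either $\norm{p_jHp_j}\le\eps$ or $\mu(p_jHp_j)\ge\delta$.
\end{proposition}

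\begin{proof}
If $H\in\R G$, apply Lemma~\ref{lem:approx} to $G$. Otherwise, choose a
maximal abelian subalgebra $\mathcal A$ containing $G$, and a symmetry
$\sigma\in\mathcal A$ as in \eqref{eq:sigma} for $G$. We claim that some
projection $Q\in\mathcal A$ has these properties:
\begin{enumerate}[label=(\alph*)]
\item $\tau(Q)=1/2$ and $\tau(QG)=0$;
\item $s\mu(QG)>3\osc(G)$ and $s\mu(Q^\perp G)>3\osc(G)$;
\item $\tau(QH)\ne0$ or $QHQ^\perp\ne0$.
\end{enumerate}
To check (b) we use, for $Q$ and for $Q^\perp$, the estimate
\begin{equation}\label{eq:Qmass}
\mu(QG)\ge2\tau(QG\sigma)-2\norm G\,|\tau(Q\sigma)|,
\end{equation}
which holds whenever $\tau(Q)=1/2$.

Suppose first that $H\in\mathcal A$. Let $\psi\ne0$ be the component of
$H$ orthogonal to $G$ in $L^2$. For small $t>0$, apply \ref{Q3} to
$\varphi=\frac12+t\psi$ and $\mathcal F=\{1,G,H,\sigma,G\sigma\}$. Then
(a) holds and $\tau(QH)=t\norm\psi_2^2\ne0$. The right side of
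\eqref{eq:Qmass} is $\mu(G)+O(t)$ for both $Q$ and $Q^\perp$, which gives
(b).

Suppose next that $H\notin\mathcal A$. Then $y=fHf^\perp\ne0$ for some
projection $f\in\mathcal A$. By \ref{Q3}, choose a projection
$Q_1\le f$ in $\mathcal A$ with $\tau(Q_1Y)=\tau(fY)/2$ for
$Y=1,G,\sigma,G\sigma,yy^*$. Then choose $Q_2\le f^\perp$ in $\mathcal A$
with $\tau(Q_2Y)=\tau(f^\perp Y)/2$ for
$Y=1,G,\sigma,G\sigma,y^*Q_1y$. The projection $Q=Q_1+Q_2$ satisfies (a)
and (b). It satisfies (c) because
$\norm{Q_1y(f^\perp-Q_2)}_2=\norm y_2/2$. This proves the claim.

Put $h=QHQ^\perp$ and fix $\eps>0$. Apply Lemma~\ref{lem:approx} to $QG$
in $Q\M Q$ with $\mathcal F=\{QHQ,hh^*\}$, obtaining $(p_j')$. Then apply
it to $Q^\perp G$ in $Q^\perp\M Q^\perp$, with $\mathcal F$ consisting of
$Q^\perp HQ^\perp$ and all $h^*p_j'h$, obtaining $(p_j'')$. Let
$p_j=p_j'+p_j''$. The trace identities hold, and
$\norm{p_jGp_j}\le\eps$ because $Q$ commutes with $G$. Furthermore
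\[
\tau(p_j'H)=\tau(QH)/s,\qquad \norm{p_j'Hp_j''}_2=\norm h_2/s.
\]
By (c), $\norm{p_jHp_j}_2$ has a positive lower bound independent of $j$
and $\eps$. Now use \eqref{eq:median}.
\end{proof}

\section{Paving in the low-mass case}\label{sec:low}

We start with a form of simultaneous hollowization in which the third
matrix has a nearly optimal diagonal bound.

\begin{lemma}\label{lem:hollow}
Let $d\ge2$ and $X,Q\in M_d(\C)$, with $\Tr X=0$ and $Q\ge0$. There is an
orthonormal basis $(v_j)$ with $\langle Xv_j,v_j\rangle=0$ and
$\langle Qv_j,v_j\rangle\le\Tr Q/(d-1)$ for all $j$.
\end{lemma}

\begin{proof}
We show by induction that the diagonal of $Q$ can be bounded by $b$
whenever $\Tr Q\le(d-1)b$. Take a basis from \ref{Q1} for $X$. We are done
if no diagonal entry of $Q$ exceeds $b$, and this is always so for $d=2$.
Otherwise $d\ge3$, one entry exceeds $b$, and another is below $b$. By
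\ref{Q2}, some unit vector $v$ has $\langle Xv,v\rangle=0$ and
$\langle Qv,v\rangle=b$. On $v^\perp$ the compression of $X$ has trace
zero, and that of $Q$ has trace at most $(d-2)b$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $m\ge2$, and assume that $m$ divides $n$ if $\M=M_n(\C)$. For
$X,P\in\M$ with $P\ge0$, there is a partition $p_1,\dots,p_m$ with
\[
\tau(p_j)=\frac1m,\qquad \tau(p_jX)=\frac{\tau(X)}m,\qquad
\norm{p_jPp_j}\le\frac{m\tau(P)+\norm P}{m-1}.
\]
\end{lemma}

\begin{proof}
Choose a partition $f_1,\dots,f_m$ of equal traces that commutes with $P$
and lists its spectrum in decreasing order. The numbers
$a_k=\norm{Pf_k}$ satisfy $a_{k+1}\le m\tau(Pf_k)$. Hence
$\sum_ka_k\le\norm P+m\tau(P)$.

Complete $(f_k)$ to matrix units spanning $\N\cong M_m(\C)$. Then
$P\le Q:=\sum_ka_kf_k\in\N$. Apply Lemma~\ref{lem:hollow} in $\N$ to $Q$
and to the trace-preserving conditional expectation of $X-\tau(X)$ onto
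$\N$. The resulting minimal projections of $\N$ have the stated
properties.
\end{proof}

Applying this lemma separately on the two spectral halves of $G$ prevents
the positive and negative parts of $G$ from cancelling.

\begin{proposition}\label{prop:low}
Let $m\ge2$, and assume that $2m$ divides $n$ if $\M=M_n(\C)$. Let
$A\in\M$ have trace zero and real part $G$. Suppose that $-P\le G-c\le P$
with $c\in\R$, and put
\[
b=\frac{2(m\tau(P)+\norm P)}{m-1}.
\]
There is a partition $q_1,\dots,q_m$ of equal traces such that
\[
\tau(q_jA)=0,\quad \norm{q_jPq_j}\le b,\quad
\osc(q_jGq_j)\le b,\quad \mu(q_jGq_j)\ge\mu(G).
\]
\end{proposition}

\begin{proof}
Let $c_0$ be a median of $G$, and let $\sigma=e_+-e_-$ be a symmetry as
in \eqref{eq:sigma}. Thus $\tau(e_\pm)=1/2$, with $G\ge c_0$ on $e_+$ and
$G\le c_0$ on $e_-$. Lemma~\ref{lem:spread} gives partitions $(q_j^\pm)$
of $e_\pm$ into projections of equal trace with
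\[
\tau(q_j^\pm A)=\frac{\tau(e_\pm A)}m,\qquad
\norm{q_j^\pm Pq_j^\pm}\le b_\pm:=\frac{2m\tau(e_\pm P)+\norm P}{m-1}.
\]
Put $q_j=q_j^++q_j^-$. Then $\tau(q_jA)=0$ and
\[
\norm{q_jPq_j}=\norm{P^{1/2}q_jP^{1/2}}\le b_++b_-=b.
\]
The element $q_jGq_j$ is the direct sum of two blocks, whose spectra lie
in $[c_0,c+b_+]$ and $[c-b_-,c_0]$. So its oscillation is at most $b$.
Testing it against $q_j^+-q_j^-$ shows that its mass is at least
$\tau(G\sigma)=\mu(G)$.
\end{proof}

We now fix the majorant $P$. Let $A=G+\ii H$ have trace zero and norm one.
After multiplying $A$ by $\ii$ if necessary, we may assume that
\[
\mu:=\mu(G)\ge\mu(H).
\]
Then $\mu>0$. Let $c,c'$ be medians of $G,H$, and take the supremum in
the spectral order,
\begin{equation}\label{eq:P}
P=\int_0^\infty
1_{(t,\infty)}(|G-c|)\vee1_{(t,\infty)}(|H-c'|)\,dt.
\end{equation}
By subadditivity of $\tau$ on joins and by \eqref{eq:median},
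\begin{equation}\label{eq:Pbounds}
P\ge|G-c|,\quad P\ge|H-c'|,\quad \tau(P)\le2\mu,\quad \norm P\le1+\mu.
\end{equation}
Suppose that a partition $\mathbf p$ has $r$ members, each satisfying
$\norm{pPp}\le b$. Applying \eqref{eq:dom} to $G$ and $H$, and compressing
$|H-c'|\le P$, we get
\begin{equation}\label{eq:use}
\norm{\Gamma_{\mathbf p}(A)}\le rb,\qquad
\osc(pHp)\le2b\quad(p\in\mathbf p).
\end{equation}
These two estimates also hold for every partition with $b=1$.

\section{Hierarchical assembly and the factor bound}\label{sec:assembly}

\subsection{Assembly}

\begin{lemma}\label{lem:assembly}
Let $A\in\M$, let $\mathbf p=(p_1,\dots,p_r)$ be a partition, and let
$L>\pi r/2$ be an integer. Let $B_j,D_j\in p_j\M p_j$ with $B_j=B_j^*$ and
$\norm{B_j}\le\pi$. Then $B=B_{\mathbf p}+L^{-1}\sum_jB_j$ has norm at
most $\pi$, and some $D\in\M$ satisfies
\begin{gather*}
\partial_B(D)=A-\sum_jp_jAp_j+\sum_j\partial_{B_j}(D_j),\\
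\norm D\le\frac{\norm{\Gamma_{\mathbf p}(A)}}{1-\pi r/(2L)}
+L\max_j\norm{D_j}.
\end{gather*}
\end{lemma}

\begin{proof}
We have $\norm B\le\pi-\pi/r+\pi/L\le\pi$. Put
$\beta=\Ad\exp(\ii L^{-1}\sum_jB_j)$. It commutes with $\alpha$ and $E$,
and it satisfies $\norm{\beta-1}\le2\pi/L$ and $\partial_B=\alpha\beta-1$.
On $\ker E$, \eqref{eq:Gamma} gives
\[
\alpha\beta-1=(\alpha-1)\bigl(1+\Gamma_{\mathbf p}\alpha(\beta-1)\bigr),
\qquad
\norm{\Gamma_{\mathbf p}\alpha(\beta-1)}\le\frac{\pi r}{2L}<1.
\]
Hence
$D'=(1+\Gamma_{\mathbf p}\alpha(\beta-1))^{-1}\Gamma_{\mathbf p}(A)$
solves $\partial_B(D')=A-E(A)$.

The element $D''=\sum_{k=0}^{L-1}\beta^k(\sum_jD_j)$ is fixed by
$\alpha$. Therefore
\[
\partial_B(D'')=(\beta^L-1)\Bigl(\sum_jD_j\Bigr)=\sum_j\partial_{B_j}(D_j).
\]
Take $D=D'+D''$.
\end{proof}

For $\mathrm{II}_1$ factors we iterate this step along an infinite tree of
projections. The root is $1$. The children of a node $p$ form a partition
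$\mathbf p$ of $p$ with $r(p)\ge1$ members.

\begin{proposition}\label{prop:tree}
Let $A\in\M$. Suppose that each node $p$ carries a number $\Phi(p)\ge0$
and an integer $L(p)>\pi r(p)/2$ such that
\begin{equation}\label{eq:tree}
\frac{\norm{\Gamma_{\mathbf p}(pAp)}}{1-\pi r(p)/(2L(p))}
+L(p)\Phi(q)\le\Phi(p)
\end{equation}
for every child $q$ of $p$. Suppose also that the maximum of
$\norm{pAp}$ over level $j$ tends to zero as $j\to\infty$. Then
$A=\partial_B(D)$ for some $B=B^*$ and some $D$ with $\norm D\le\Phi(1)$.
\end{proposition}

\begin{proof}
Assign $B=D=0$ to the nodes of level $j$, and apply
Lemma~\ref{lem:assembly} level by level up to the root. This gives
$B^{(j)}$ and $D^{(j)}$ with $\norm{D^{(j)}}\le\Phi(1)$ and
\[
\partial_{B^{(j)}}(D^{(j)})=A-\sum_{p\text{ of level }j}pAp.
\]
The right side tends to $A$ in norm. Since every $L(p)\ge2$, we have
$\norm{B^{(j+1)}-B^{(j)}}\le2^{-j}\pi$, so $B^{(j)}$ converges in norm to
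some $B$. Then $\partial_B(D^{(j)})\to A$ in norm. Any weak$^*$ cluster
point $D$ of $(D^{(j)})$ satisfies $\partial_B(D)=A$.
\end{proof}

\subsection{Proof of \eqref{eq:main} for matrices}
Let $A\in M_n(\C)$ have trace zero and norm one, and use the notation of
\eqref{eq:P}. By Lemma~\ref{lem:hollow}, there is an orthonormal basis
$(v_j)$ with
\[
\langle Av_j,v_j\rangle=0,\qquad
\langle Pv_j,v_j\rangle\le\frac{2\mu n}{n-1}.
\]
For the corresponding rank-one partition $\mathbf p$, we have
$A=\partial_{B_{\mathbf p}}(\Gamma_{\mathbf p}(A))$. By \eqref{eq:Gamma}
and \eqref{eq:use}, the norm of $\Gamma_{\mathbf p}(A)$ is at most $n/4$
and at most $2\mu n^2/(n-1)$. We may therefore assume that
\[
n>16000,\qquad n\mu>1999,\qquad \langle Pv_j,v_j\rangle\le2.01\mu.
\]
Choose parameters as follows:
\[
(m,s,b)=
\begin{cases}
(1,\ 128,\ 1),&\mu>1/16,\\
\bigl(\lceil1/(2\mu)\rceil+3,\ 32,\ 8.2\mu\bigr),&\mu\le1/16.
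\end{cases}
\]
In both cases $msb\le200$.

To arrange divisibility we set aside a few basis vectors. Let $z$ be the
remainder of $n$ modulo $2ms$, and let $Z$ project onto the span of
$v_1,\dots,v_z$. We have $z<256$ in the first case and $z<48/\mu$ in the
second, so $z/n<1/40$. Let $A',G',P'$ denote the compressions to
$Z^\perp$. Then $A'$ has trace zero, and the normalized trace of $P'$ is
at most $2.06\mu$. We claim that
\begin{equation}\label{eq:keep}
\mu(G')\ge\tfrac45\mu.
\end{equation}

We may assume that $\mu(G')\le\mu$. A median $c''$ of $G'$ then satisfies
$|c''-c|\le2\mu$, by \eqref{eq:median}. Put $\widehat G=G-c$ and take
$\sigma$ as in \eqref{eq:sigma}. Since
$|\Tr(Z\sigma Z\widehat G)|\le\Tr(Z|\widehat G|)$, expanding
$Z^\perp\sigma Z^\perp$ gives
\[
\Tr(Z^\perp\sigma Z^\perp\widehat G)
\ge n\mu-3\Tr(Z|\widehat G|)\ge n\mu-6.03\mu z.
\]
On the other hand $|\Tr(Z^\perp\sigma)|\le z$, so the left side is at
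most $(n-z)\mu(G')+2\mu z$. Together with $z/n<1/40$, this proves
\eqref{eq:keep}.

If $\mu>1/16$, put $q_1=Z^\perp$. Then $s\mu(G')>6\ge3\osc(G')$.
If $\mu\le1/16$, apply Proposition~\ref{prop:low} to $A'$ and $P'$.
Since $m-1\ge(1+4\mu)/(2\mu)$, its bound is at most
\[
4.12\mu+\frac{2(1+3.06\mu)}{m-1}\le b.
\]
The resulting projections $q_j$ satisfy
$s\mu(q_jGq_j)\ge25.6\mu\ge3b\ge3\osc(q_jGq_j)$.

In either case the rank of each $q_j$ is a multiple of $2s$, and
Proposition~\ref{prop:highmat} splits it into $s$ projections. Adjoin the
$z$ rank-one projections onto $v_1,\dots,v_z$. We obtain a partition
$\mathbf p$ with $r\le3ms$ members, each satisfying $pGp=0$ and
$\tau(pH)=0$. When $\mu\le1/16$, each also satisfies $\norm{pPp}\le b$.
Thus \eqref{eq:use} holds in both cases.

By Lemma~\ref{lem:order}, $pAp=\ii\,pHp=\partial_{B_p}(D_p)$ with
$\norm{B_p}\le\pi$ and $\norm{D_p}\le b$. Lemma~\ref{lem:assembly} with
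$L=3r$ now gives $A=\partial_B(D)$, where
\[
\norm D\le\Bigl(\frac1{1-\pi/6}+3\Bigr)rb\le5.1\cdot600<4000.
\]
\qed

\subsection{Proof of \eqref{eq:main} for type $\mathrm{II}_1$ factors}
We build a tree for Proposition~\ref{prop:tree}, two levels at a time.
Every node $p$ will satisfy $\tau(pAp)=0$. At even levels we put
$\Phi(p)=4000\norm{pAp}$. If $pAp=0$ at an even level, we take $p$ as its
own only child from then on, with $L=2$ and $\Phi=0$.

Otherwise we pass to the corner $p\M p$ and rescale. It therefore
suffices to construct two levels below the root when $\norm A=1$. Use the
notation of \eqref{eq:P}, and put
\[
(m,s,b)=
\begin{cases}
(1,\ 146,\ 1),&\mu\ge1/24,\\
\bigl(\lceil1/(3\mu)\rceil+2,\ 32,\ 10\mu\bigr),&\mu<1/24.
\end{cases}
\]
In both cases $msb\le147$. In the first case let $q_1=1$. In the second,
take $q_1,\dots,q_m$ from Proposition~\ref{prop:low}. By
\eqref{eq:Pbounds}, its bound is at most
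\[
4\mu+\frac{2(1+3\mu)}{m-1}\le b.
\]
In either case $s\mu(q_jGq_j)>3\osc(q_jGq_j)$ for all $j$.

Apply Proposition~\ref{prop:highII} in each $q_j\M q_j$, and let $\delta$
be the least of the resulting constants. Put $s_*=6b/\delta+2$. Only now
choose $\eps\in(0,1/4)$, so small that
\begin{equation}\label{eq:eps}
1.02\,(10b+s_*\eps)+100s_*\cdot8000\,\eps\le11b.
\end{equation}
The proposition gives a partition $\mathbf p$ with $r=ms$ members, for
which \eqref{eq:use} holds. These are the children of the root. Put
$L(1)=2r$ and $\Phi(p)=11b$ for $p\in\mathbf p$. Then \eqref{eq:tree}
holds at the root, because
\[
\frac{rb}{1-\pi/4}+22rb\le26.7\cdot147<4000.
\]

Fix a child $p$, and write $G_p=pGp$ and $H_p=pHp$. Thus
$\norm{G_p}\le\eps$ and $\osc(H_p)\le2b$. If $\norm{H_p}\le\eps$, take
$p$ as its own only child, with $L(p)=2$. Then \eqref{eq:tree} follows
from \eqref{eq:eps}.

Otherwise $\mu(H_p)\ge\delta$. Let $s'$ be the least even integer with
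$s'\mu(H_p)>3\osc(H_p)$. Then $s'\le s_*$ and
\[
s'\mu(H_p)\le3\osc(H_p)+2\mu(H_p)\le4\osc(H_p).
\]
Apply Lemma~\ref{lem:approx} to $H_p$ with $\mathcal F=\{G_p\}$. It gives
a partition $\mathbf p'$ of $p$ into $s'$ projections $q$, with
$\tau(qAq)=0$ and $\norm{qAq}\le2\eps$. Using \eqref{eq:Gamma} for $G_p$,
we find
\[
\norm{\Gamma_{\mathbf p'}(pAp)}
\le5\osc(H_p)+\eps+\frac{s'\eps}4\le10b+s_*\eps.
\]
With $L(p)=100s'$, inequality \eqref{eq:tree} again follows from
\eqref{eq:eps}.

The norms of the compressions never increase along the tree, and they are
at least halved every two levels. Proposition~\ref{prop:tree} completes
the proof.\qed

\section{Self-adjoint elements}\label{sec:sa}

For matrices, the upper bound in Theorem~\ref{thm:sa} is contained in
Lemma~\ref{lem:order}. In a $\mathrm{II}_1$ factor, the transformation
supplied by \ref{Q4} need not be implemented by a unitary of $\M$. We use
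it only to choose towers, and we correct the resulting error repeatedly.

\begin{lemma}\label{lem:kakutani}
Let $\M$ be of type $\mathrm{II}_1$ and let $\eta>0$. Let $h=h^*\in\M$ have
trace zero and commute with a countable partition $\mathcal P$. Then
$\mathcal P$ has a countable refinement $(e_{a,k})$, where $0\le k<n_a$
and $2\le n_a<\infty$, that commutes with $h$ and has the following
properties. There are partial isometries $v_{a,k}$ from $e_{a,0}$ to
$e_{a,k}$, with $v_{a,0}=e_{a,0}$, and real numbers $c_a$ taking finitely
many values, such that $S_{a,k}=\sum_{l<k}v_{a,l}^*hv_{a,l}$ satisfies
\[
\norm{c_ae_{a,0}+S_{a,k}}\le\norm h+\eta,\qquad
\norm{S_{a,n_a}}\le\eta,\qquad
\sum_{a:\,c_a=c}\tau(S_{a,n_a})=0
\]
for all $a$, $k$ and $c$.
\end{lemma}

\begin{proof}
Put $\eta'=\eta/5$. Identify a separable diffuse abelian subalgebra
containing $h$ and $\mathcal P$ with $L^\infty[0,1]$. By \ref{Q4}, write
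$h=g\circ S-g$ with $\norm g_\infty\le\norm h+\eta'$. Cover the range of
$g$ by finitely many disjoint intervals $I_i$ of length at most $\eta'$,
and choose a point in each.

Let $\Omega_i$ be the set of points whose orbit meets $g^{-1}(I_i)$ but no
earlier set of this form. It is $S$-invariant, so $\int_{\Omega_i}h=0$. Up
to a null set, $\Omega_i$ is a disjoint union of first-return towers over
$\Omega_i\cap g^{-1}(I_i)$. Subdivide these into countably many towers.
We require that each level lie under a member of $\mathcal P$, and that
$h$ oscillate by at most $\eta'/n$ on each level of a tower of height $n$.
For such a tower let $c_a$ be the chosen point of $I_i$, and identify the
levels by arbitrary partial isometries of $\M$.

For a typical point $x$ of the base and $k\le n$, the sum of the first $k$
transported blocks of $h$ is within $\eta'$ of the scalar $g(S^kx)-g(x)$.
Since $g(x),g(S^nx)\in I_i$, the first two estimates hold with
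$\norm h+3\eta'$ and $2\eta'$ on the right.

Finally, divide each level into two halves of equal measure, and stack the
second half-tower on the first. This makes every height at least two, and
it changes the bounds to $\norm h+5\eta'$ and $4\eta'$. The trace identity
is $\int_{\Omega_i}h=0$.
\end{proof}

\begin{proposition}\label{prop:sa}
Let $\M$ be of type $\mathrm{II}_1$, let $A=A^*\in\M$ have trace zero, and
let $\eps>0$. Then $A=UDU^*-D$ with $U$ unitary and
$\norm D\le(1+\eps)\norm A$.
\end{proposition}

\begin{proof}
In the setting of Lemma~\ref{lem:kakutani}, put
\[
f_c=\sum_{c_a=c}e_{a,0},\qquad h'=\sum_aS_{a,n_a},\qquad
t=\sum_av_{a,n_a-1}.
\]
Let $V$ be a unitary of the base corner $(\sum_cf_c)\M(\sum_cf_c)$ that
commutes with every $f_c$. Let $D'$ be an element of that corner that
commutes with every $e_{a,0}$. Define
\[
U=tV+\sum_a\sum_{k=1}^{n_a-1}v_{a,k-1}v_{a,k}^*,\qquad
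D=\sum_{a,k}v_{a,k}(c_a+S_{a,k}+D')v_{a,k}^*.
\]
Then $U$ is unitary, $D$ commutes with $\mathcal P$, and
$\norm D\le\norm h+\eta+\norm{D'}$. On all levels except the top ones,
$UDU^*-D$ agrees with $h$ by telescoping. Computing on the top levels gives
\begin{equation}\label{eq:lift}
h-(UDU^*-D)=t\bigl(h'-(VD'V^*-D')\bigr)t^*.
\end{equation}

Each $f_ch'$ has trace zero and norm at most $\eta$, and it commutes with
the partition of $f_c$ into the projections $e_{a,0}$. So the lemma can be
applied again in each $f_c\M f_c$. Assume $A\ne0$. Start from $h=A$ and
$\mathcal P=\{1\}$, and use $\eta_j=2^{-j-1}\eps\norm A$ at step $j\ge1$.
The bases at step $j$ have total trace at most $2^{-j}$.

Take $V=1$ and $D'=0$ on those bases and lift back to $\M$. By
\eqref{eq:lift}, the resulting $U_j,D_j$ satisfy
\[
\norm{A-(U_jD_jU_j^*-D_j)}\le\eta_j,\qquad
\norm{D_j}\le\norm A+2\sum_l\eta_l=(1+\eps)\norm A.
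\]
The lifting formulas also give $\norm{U_{j+1}-U_j}_2\le2\cdot2^{-j/2}$ and
$\norm{D_{j+1}-D_j}\le\eta_j+\eta_{j+1}$. Hence $U_j$ converges in $L^2$ to
a unitary and $D_j$ converges in norm. The limits have the required
properties.
\end{proof}

\section{Passage to arbitrary finite von Neumann algebras}
\label{sec:finite}

We follow \cite[Section~6]{Wang}, adding the requirement that one factor
be unitary.

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the upper bound in
Theorem~\ref{thm:sa}]
Let $K=4000$, or $K=1+\eps$ if $A=A^*$. Sections~\ref{sec:assembly}
and~\ref{sec:sa} give $A=UDU^*-D$ with $\norm D\le K\norm A$ whenever $\M$
is a factor.

Suppose that $\M$ has separable predual, and write
$\M=\int^\oplus\M_x\,d\nu(x)$ for its central decomposition. Almost every
$A_x$ has trace zero and norm at most $\norm A$, and it is self-adjoint if
$A$ is. After discarding a null set, the total space of the field is
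standard Borel, and the algebraic operations and the norm are Borel
\cite[Section~8]{VW}. Thus the triples $(x,u,d)$ with $u,d\in\M_x$ and
\[
u^*u=uu^*=1,\qquad udu^*-d=A_x,\qquad \norm d\le K\norm A
\]
form a Borel set. Almost all of its fibers are nonempty. The Jankov--von
Neumann theorem \cite[Theorem~18.1]{Kechris} provides a measurable section,
whose direct integral is the required pair $(U,D)$.

Suppose next that $\M$ has a faithful normal tracial state. By Dixmier's
theorem \cite[Theorem~8.3.6]{KR}, some sequence of convex combinations of
unitary conjugates of $A$ tends to zero in norm. Let $\N$ be generated by
$A$ and the countably many unitaries involved. Then $\N$ is a unital
subalgebra with separable predual. Applying $T_\N$ to the convex
combinations gives $T_\N(A)=0$, so the previous case applies in $\N$.

In general, $\M$ is a direct product of algebras with faithful normal
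tracial states. The unitaries and the uniformly bounded elements $D$
obtained in the summands combine to give \eqref{eq:main}.

Finally, $A=[U,DU^*]$. Writing $U=e^{\ii B}$ with $B=B^*$ and
$\norm B\le\pi$, we also have
\[
A=\Bigl[B,\ \ii\int_0^1e^{\ii tB}De^{-\ii tB}\,dt\Bigr].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The sum telescopes to $U^NDU^{-N}-D$. For the paving, divide the circle
into $N$ equal arcs with midpoints $\zeta_j$, and let $p_j$ be the
corresponding spectral projections of $U$; some may be zero. Then
\[
p_jAp_j=[(U-\zeta_j)p_j,\ p_jCp_j],\qquad
\norm{(U-\zeta_j)p_j}\le\pi/N,
\]
which gives both assertions about $p_jAp_j$.

For optimality take $A=e-\tau(e)$, where $e$ is a nonzero projection of
small trace in a finite factor. A pinching by $N$ projections is an average
of $N$ unitary conjugates. Every such average of $A$ has norm at least
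$1/N-\tau(e)$.
\end{proof}

\section{The size of the constant}\label{sec:lower}

The following proposition completes the proof of Theorem~\ref{thm:sa},
since $\theta$ can be made arbitrarily small in the algebras named there.

\begin{proposition}
Let $\sigma$ be a symmetry in a finite factor, with
$\theta=\tau(\sigma)\in(0,1)$, and let $A=\sigma-\theta$. If $A=[B,C]$, then
\[
\norm B\norm C\ge1-\theta=\frac{1-\theta}{1+\theta}\,\norm A.
\]
\end{proposition}

\begin{proof}
Suppose that $\norm B\norm C<1-\theta$. Then
\[
BC=\sigma+(CB-\theta),\qquad CB=-\sigma+(BC+\theta),
\]
and both perturbations have norm less than $1$. Along the segments from
$\sigma$ to $BC$ and from $-\sigma$ to $CB$, the spectrum therefore avoids
the imaginary axis. The Riesz idempotent of the right half-plane varies
continuously along each segment, so its trace is constant. This trace is
$(1+\theta)/2$ for $BC$ and $(1-\theta)/2$ for $CB$.

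But $BC$ and $CB$ are invertible, so $B$ is invertible and the two products
are similar. Their Riesz idempotents must then have the same trace, a
contradiction.
\end{proof}

Taking real and imaginary parts in \eqref{eq:main} shows that any two
self-adjoint elements of $\ker T_\M$ are coboundaries for one and the same
unitary. This fails for three elements. Indeed, an eigenvector of $U$ gives
expectation zero to every $UDU^*-D$, whereas no unit vector in $\C^2$ gives
expectation zero to all three Pauli matrices.

The value $4000$ reflects several deliberately coarse estimates. We do not
know whether the constant $1+\eps$ of Theorem~\ref{thm:sa} is valid without
the assumption $A=A^*$.

\end{document}
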